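\documentclass[12pt]{amsart}
\usepackage[margin=1.3in]{geometry}
\usepackage{amsmath,amssymb,amsthm,hyperref}
\numberwithin{equation}{section}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{prop}[equation]{Proposition}
\newtheorem{cor}[equation]{Corollary}
\newtheorem*{thmA}{Theorem A}
\newtheorem*{thmB}{Theorem B}
\newtheorem*{thmC}{Theorem C}
\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\XX}{\mathcal X}
\newcommand{\id}{\mathrm{id}}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\Log}{Log}

\title[Landing for non-escaping exponential maps]{Landing at repelling cycles for non-escaping exponential maps}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that if the singular value of an exponential map $e^z+\kappa$ does not escape, then every repelling periodic point is the landing point of a periodic ray. This was known for bounded singular orbits, and in general up to one exceptional cycle. We also obtain a Yoccoz inequality for exponential maps and exclude non-escaping parameters from ghost limbs. The tools are a bound on pullbacks at the turning heights of the singular orbit and a Wanderers Inequality for the quotient torus of the cycle.
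\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Two landing theorems underlie the combinatorial study of polynomials with connected Julia set. Douady and Hubbard showed that every periodic external ray lands at a repelling or parabolic periodic point \cite{DH}. Douady showed that every such point is reached by a periodic ray; see \cite{Hu} and also \cite{EL}. The second theorem has a quantitative counterpart, the Pommerenke--Levin--Yoccoz inequality \cite{Po,Le,Hu}. These results explain why no ``ghost limbs'' are attached to the hyperbolic components of the Mandelbrot set at irrational angles.

The exponential maps $E_\kappa(z)=e^z+\kappa$ also have dynamic rays \cite{DK,SZ1}. Here connectedness of the Julia set is replaced by the condition that the singular value $\kappa$ does not escape to $\infty$. Schleicher and Zimmer proved both landing theorems for attracting, parabolic and postsingularly finite parameters \cite{SZ2}. Rempe proved the first theorem for all non-escaping parameters, and the second with the possible exception of a single cycle \cite{Re}. Benini and Lyubich showed that this cycle cannot be repelling when the singular orbit is bounded \cite{BL}, and Benini and Rempe extended their theorem to all entire functions with bounded postsingular set \cite{BR}. Repelling cycles at which no periodic ray lands are called \emph{rationally invisible} by Benini and Fagella, who bounded their number for a large class of maps \cite{BF}.

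To our knowledge, it has remained open whether an exponential map can have such a cycle when its singular orbit is unbounded but does not escape. This case includes the parameters with dense singular orbit, which are topologically generic in the bifurcation locus. The question is tied to the lack of a Yoccoz inequality in this family; see \cite{Re,RS}. The difficulty is that the known proofs pull back an open set free of postsingular points, and a dense orbit leaves no such set.

In this article we settle the remaining case. One step resembles an argument from the near-degenerate regime of Kahn and Lyubich \cite{K,KL}, specifically the proof of the Wanderers Theorem of Kahn, Kapiamba and Lyubich \cite{KKL}. Near-degenerate methods have recently been extended to maps of unbounded degree by Drach \cite{Dr}, and to classes of entire functions without asymptotic values by Drach and Dudko (see the survey \cite{Du}). For exponential maps, the asymptotic value is the source of the problem.

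\subsection{Statement of the main result}

We write $c_1=\kappa$ and $c_{j+1}=E_\kappa(c_j)$ for the singular orbit, and call $\kappa$ \emph{escaping} if $c_j\to\infty$. Periodic rays are defined in \S\ref{ss:rays}.

\begin{thmA}
If $\kappa$ is not escaping, then every repelling periodic point of $E_\kappa$ is the landing point of a periodic ray.
\end{thmA}

A parabolic cycle attracts the singular orbit, so parabolic points are covered by \cite{SZ2}. Together with \cite{Re}, Theorem A therefore gives both landing theorems for every non-escaping exponential map.

The hypothesis cannot be dropped. For real $\kappa>-1$, no periodic ray lands at the two non-real fixed points in the strip $|\im z|<\pi$. Indeed, such a ray and its images could not meet the lines $\im z\in\pi\Z$. Its address would then be $000\dots$, and the ray with that address is real.

Theorem A follows from a quantitative statement. Let us call $T>0$ a \emph{turning height} for $\kappa$ if, for every $j$,
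\begin{equation}\label{eq:turning}
\re c_j>T\quad\Longrightarrow\quad |c_i|\ge e^T/2\ \text{ for some }1\le i<j .
\end{equation}
Thus the orbit may enter the half-plane $\re z>T$, but only after an earlier excursion to modulus $e^T/2$. Every non-escaping parameter has arbitrarily large turning heights (Lemma \ref{lem:turning}).

\begin{thmB}
For all $n,M\ge1$ there is $T_0$ with the following property. Let $|\kappa|\le M$, and let $E_\kappa$ have a repelling cycle of period $n$ and multiplier $\rho$ in the disk $|z|\le M$. Suppose that $T\ge T_0$ is a turning height and that $\log|\rho|\ge e^{-T/10}$. Then a cycle of periodic rays lands on this cycle. The rays have period $nq$ and rotation number $p/q$, where, for a suitable branch of $\log\rho$,
\begin{equation}\label{eq:yoccoz}
\Big|\log\rho-2\pi i\frac pq\Big|^2\le\frac{36\,nT}{q}\,\log|\rho| .
\end{equation}
\end{thmB}

Inequality \eqref{eq:yoccoz} places $\log\rho$ in the closed disk of radius $18nT/q$ tangent to the imaginary axis at $2\pi ip/q$. This is the shape of the Yoccoz inequality, with the logarithm of the degree replaced by a multiple of $T$.

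Finally, let us call $\kappa$ \emph{regular} if every periodic ray of $E_\kappa$ lands at a repelling point. By \cite{Re}, all non-escaping parameters without a parabolic cycle are regular. Along a ghost limb, an indifferent cycle would turn repelling while the periodic rays keep landing as before. This can happen only at escaping parameters:

\begin{thmC}
Let $Y$ be a connected set of regular parameters, and let $\alpha(\kappa)$ be a fixed point of $E_\kappa^n$ that depends continuously on $\kappa\in Y$. If $\alpha(\kappa)$ is non-repelling for one $\kappa\in Y$, then it is non-repelling for every non-escaping $\kappa\in Y$.
\end{thmC}

\subsection{Outline of the proof}

The Wanderers Theorem \cite[Appendix D]{KKL} concerns paths in a branched cover that run through a long chain of rectangles. Its proof passes to a Galois cover, where overlaps between the projected rectangles can be counted by deck transformations. The count bounds the multiplicity of the projection independently of the degree. A metric pulled back from the base then has small area and makes every path long, so the family of paths is narrow.

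Our length--area step has a similar shape, for a Galois cover of infinite degree, the projection from the linearizing plane of the cycle to its quotient torus. In place of rectangles we use \emph{sheets}. These are inverse branches of the linearizer over a fixed \emph{window} in the half-plane $\re z>T$. The window is long enough to contain a fundamental segment of a ray, and its hyperbolic diameter is $O(T)$. Each sheet has a successor, obtained by pulling back once. A chain of $H$ sheets has length at least about $H\log|\rho|$ in the flat metric of the torus. If the sheets are distinct and project with bounded multiplicity, then the length--area inequality gives $H\log|\rho|=O(T)$. So the chain closes up, and a closed chain carries a periodic ray.

Two things have to be checked: that the sheets exist, although the singular orbit may be dense in the window, and that the multiplicity is bounded. Both follow from one estimate. A univalent pullback of the window is disjoint from its translate by $2\pi i$, so by Koebe's theorem its diameter is $O(T)$. Hence all pullbacks along the chain stay in a disk of radius $e^{T/4}$; we call such sheets \emph{tame}. A postsingular point of the window obstructs a pullback only if its whole past lies in the earlier pullbacks. At a turning height, that past contains a point of modulus at least $e^T/2$, so there is no obstruction. For a similar reason, a tame pullback cannot return to the window after the first step, so the multiplicity is at most two.

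No theorem of \cite{KKL} is used as a black box. Working at a record of the singular orbit resembles the use of the record levels of \cite{K,KKL}. The length--area argument on the torus goes back to Yoccoz \cite{Hu}, and fundamental segments of rays are pulled back toward the cycle in \cite{BL}. The new ingredient is the use of tameness at a turning height.

Section \ref{s:exp} contains the preliminaries. In Section \ref{s:sheets} we deduce Theorems A and B from four propositions, which are proved in Sections \ref{s:tame}--\ref{s:chains}. Theorem C is proved in Section \ref{s:ghost}. The standard hyperbolic estimates that we need are collected in Appendix \ref{app}.

\subsection{Future perspective}

We do not know whether the condition $\log|\rho|\ge e^{-T/10}$ can be removed from Theorem B. For bounded singular orbits, it costs only a logarithm (Corollary \ref{cor:bounded}). Our argument also uses that there is a single singular orbit. Two unbounded orbits may make their excursions in alternation and have no large turning height in common. The analogue of Theorem A for the cosine family is therefore a natural next question.

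\subsection{Terminology and notation}

We write:
\begin{itemize}
\item $E=E_\kappa$, and $F(t)=e^t-1$, a homeomorphism of $(0,\infty)$;
\item $L_a(z)=\Log(z-\kappa)+2\pi ia$ for $a\in\Z$ and $\re z>\re\kappa$, the inverse branches of $E$;
\item $C$ for positive constants that depend only on $n$ and $M$ and may change from line to line;
\item $\|Du\|$ for the norm of a derivative, from the hyperbolic metric (of curvature $-1$) to the Euclidean metric.
\end{itemize}

\section{Exponential maps}\label{s:exp}

\subsection{Rays}\label{ss:rays}

An \emph{address} is a sequence $s=(s_0,s_1,\dots)$ of integers, and $\sigma$ is the shift. We recall the construction of ray tails from \cite{DK,SZ1}, with the constants that we need.

\begin{lemma}\label{lem:tails}
Let $A\ge2$ and $e^{t}\ge100(A+|\kappa|)$.
\begin{enumerate}
\item If $|a|\le A$ and $|z-F(t)|\le7A$, then $|L_a(z)-t-2\pi ia|\le1$.
\item If $|s_j|\le A$ for all $j$, then
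$$g_s(t)=\lim_{k\to\infty}L_{s_0}\circ\dots\circ L_{s_{k-1}}(F^k(t))$$
exists and is continuous in $(t,\kappa)$. Moreover,
$$|g_s(t)-t-2\pi is_0|\le1,\qquad g_s(t)=L_{s_0}\big(g_{\sigma s}(F(t))\big).$$
\end{enumerate}
\end{lemma}

\begin{proof}
In (1) we have $|(z-\kappa)e^{-t}-1|\le1/10$. This gives the claim, and also $|L_a'(z)|\le1/2$. As $2\pi A+1\le7A$, the map $L_a$ sends the closed disk of radius $7A$ about $F(t)$ into the one about $t$, and contracts by a factor $1/2$. So the limit in (2) is uniform, and its properties follow.
\end{proof}

Let $s$ be periodic. Suppose that the tails of $s$ and of its shifts extend continuously to $(0,\infty)$, preserving the relation $E(g_s(t))=g_{\sigma s}(F(t))$. The extensions are then unique, since $E$ is a local homeomorphism, and they form a \emph{cycle of periodic rays}. Its period is the period of $s$. The ray $g_s$ \emph{lands} at $w$ if it extends in this way and $g_s(t)\to w$ as $t\to0$.

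\subsection{Turning heights}

\begin{lemma}\label{lem:turning}
A non-escaping parameter has arbitrarily large turning heights.
\end{lemma}

\begin{proof}
If the singular orbit is bounded, then \eqref{eq:turning} holds vacuously for large $T$. Otherwise, choose $R$ such that $|c_N|\le R$ for infinitely many $N$. Along these $N$, the record $y=\max_{j\le N}|c_j|$ tends to infinity. Once $y>R$, it is attained at some $i<N$. For $j<N$ we have
$$e^{\re c_j}=|c_{j+1}-c_1|\le2y .$$
Set $T=\log 2y$. If $\re c_j>T$, then $j\ge N>i$, and $|c_i|=e^T/2$.
\end{proof}

\subsection{The linearizing surface}

Let $\alpha_\nu=E^\nu(\alpha_0)$, $\nu\in\Z/n\Z$, be a repelling cycle of period $n$ and multiplier $\rho$, with $|\kappa|\le M$ and $|\alpha_\nu|\le M$. Fix $\mu$ with $\mu^n=\rho$, and put $\chi=\log|\mu|$. Then $0<\chi\le M$.

Let $\Phi_0$ be the Poincar\'e function at $\alpha_0$. It is entire and satisfies $\Phi_0(0)=\alpha_0$, $\Phi_0'(0)=1$ and $\Phi_0(\rho\zeta)=E^n(\Phi_0(\zeta))$. For $\nu\ge0$, the function $\Phi_\nu(\zeta)=E^\nu(\Phi_0(\mu^{-\nu}\zeta))$ depends only on $\nu$ modulo $n$. We set
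$$\XX=(\Z/n\Z)\times\C,\qquad\Phi(\nu,\zeta)=\Phi_\nu(\zeta),\qquad\tau(\nu,\zeta)=(\nu+1,\mu\zeta).$$
Then $\Phi\circ\tau=E\circ\Phi$. Since $E'$ never vanishes, $\Phi$ is a local homeomorphism.

The flat metric $|d\zeta|/|\zeta|$ on $\{\zeta\ne0\}$ is $\tau$-invariant. The quotient by $\tau$ is a torus of area $2\pi n\chi=2\pi\log|\rho|$. For $x=(\nu,\zeta)$ we define the \emph{height} and the \emph{reach}
$$\eta(x)=\log|\zeta|,\qquad\omega(x)=\sup_{k\ge1}|\Phi(\tau^{-k}x)| .$$
Note that $\eta(\tau^{-1}x)=\eta(x)-\chi$ and $\omega(\tau^{-1}x)\le\omega(x)$.

\begin{lemma}\label{lem:linear}
There is $\delta$ with $\chi/C\le\delta\le1$ such that, on the disk $|\zeta|<\delta$, each $\Phi_\nu$ is injective and satisfies $1/C\le|\Phi_\nu'|\le C$.
\end{lemma}

\begin{proof}
We have $|\alpha_\nu-\kappa|\ge e^{-M}$ for all $\nu$. So the branch $G$ of $E^{-n}$ that fixes $\alpha_\nu$ is defined on a disk of radius $1/C$ about $\alpha_\nu$, on which $|G''|\le C$. As $|G'(\alpha_\nu)|=e^{-n\chi}\le1-\chi/C$, the map $G$ contracts a disk of radius $\chi/C$ about $\alpha_\nu$. The Koenigs coordinate $\lim\rho^k(G^k-\alpha_\nu)$ is univalent on this disk, and its inverse is $\zeta\mapsto\Phi_\nu(\zeta/\Phi_\nu'(0))$. For $0\le\nu<n$, the number $|\Phi_\nu'(0)|=|(E^\nu)'(\alpha_0)|e^{-\nu\chi}$ lies in $[1/C,C]$. The lemma now follows from Koebe's theorems.
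\end{proof}

We write $\XX_\delta=\{|\zeta|<\delta\}\subset\XX$. Then $|\Phi|\le C$ on $\XX_\delta$, and $\Phi_\nu(\{|\zeta|<\delta\})$ contains the disk of radius $\delta/C$ about $\alpha_\nu$.

\section{Sheets}\label{s:sheets}

In Sections \ref{s:sheets}--\ref{s:chains} we work under the hypotheses of Theorem B, with $T$ large in terms of $n$ and $M$. In particular,
\begin{equation}\label{eq:chi}
1/\chi\le ne^{T/10}\qquad\text{and}\qquad\delta\ge e^{-T/10}/C .
\end{equation}
We put
$$A=e^{T/4},\qquad b=F(2T).$$
Lemma \ref{lem:tails} applies with this $A$ for all $t\ge2T$.

\subsection{The window}

For $0\le r\le3$, let $D_r$ be the open disk of radius $4T+r$ about the point $2T$, in the hyperbolic metric of the half-plane $\re z>T$. We call $D_1$ the \emph{window}. By Lemma \ref{lem:nested},
\begin{equation}\label{eq:diam}
\operatorname{diam}_{D_1}D_0\le9T\qquad\text{and}\qquad\operatorname{diam}_{D_2}D_1\le9T,
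\end{equation}
where the subscript indicates the domain whose hyperbolic metric is used.

The distance $d$ from $2T$ to $z$ in the half-plane satisfies
$$e^d\le2\cosh d=2+\frac{|z-2T|^2}{T(\re z-T)} .$$
Hence $D_0$ contains the segment $\{2T+iy:|y|\le2e^{2T}\}$ and the rectangle
$$Q=\{2T-1\le\re z\le2e^{2T},\ |\im z|\le8A\}.$$
Let $\Delta=\{|z-b|\le7A\}$. By Lemma \ref{lem:tails},
\begin{equation}\label{eq:inside}
\Delta\subset Q,\quad L_a(\Delta)\subset Q,\quad g_s([2T,b])\subset Q,\quad g_s(b)\in\Delta
\end{equation}
whenever $|a|\le A$ and all $|s_j|\le A$.

\subsection{Tame sheets}

A \emph{sheet} is a holomorphic map $\psi\colon D_1\to\XX$ with $\Phi\circ\psi=\id$. Since $\Phi$ is a local homeomorphism, two sheets either coincide or have disjoint images. Since $|\Phi|\le C<T$ on $\XX_\delta$, every sheet avoids $\XX_\delta$. So we can choose a holomorphic logarithm $u_\psi$ of the $\zeta$-coordinate of $\psi$. Then $e^{u_\psi}$ is injective, and $\re u_\psi=\eta\circ\psi$.

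We call $\psi$ \emph{tame} if $\omega\le A$ on $\psi(D_1)$. In this case $\Phi\circ\tau^{-1}\circ\psi$ is an inverse branch of $E$ bounded by $A$. It therefore equals $L_a$ for an integer $a$ with $|a|\le A$, the \emph{digit} of $\psi$. We say that a sheet $\psi'$ \emph{follows} $\psi$ if
$$\psi'(L_a(b))=\tau^{-1}\psi(b).$$

The first two propositions produce sheets.

\begin{prop}\label{prop:start}
There is $x_0\in\XX$ such that $\Phi(x_0)\in D_0$, $\omega(x_0)\le CT/\chi$ and $\eta(x_0)\le\log(CT)$.
\end{prop}

\begin{prop}\label{prop:extend}
Suppose that $\Phi(x)\in D_0$, $\omega(x)\le A$ and $\eta(x)\le A$. Then $x$ lies in the image of a sheet $\psi$ such that
$$\omega\le\omega(x)+63T\ \text{ on }\psi(D_1),\qquad\eta\le\eta(x)+63T\ \text{ on }\psi(D_0).$$
\end{prop}

The third bounds the length of a chain of distinct sheets.

\begin{prop}[Wanderers Inequality]\label{prop:wander}
Let $\psi_1,\dots,\psi_N$ be distinct tame sheets, and let $z_h,z_h'\in D_0$. Then
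$$\Big(\sum_{h=1}^N|u_{\psi_h}(z_h)-u_{\psi_h}(z_h')|\Big)^2\le36\,NT\log|\rho| .$$
\end{prop}

The fourth turns a closed chain into a ray.

\begin{prop}\label{prop:closed}
Let $\psi_j$, $j\in\Z/N\Z$, be distinct tame sheets such that $\psi_{j+1}$ follows $\psi_j$ for all $j$. Then the conclusion of Theorem B holds, with $nq=N$.
\end{prop}

Taking these for granted for now, we prove the main results.

\begin{proof}[Proof of Theorem B]
Let $H=\lceil e^{T/5}\rceil$, and let $x_0$ be given by Proposition \ref{prop:start}. We construct points $x_h$ and tame sheets $\psi_h$ through them, for $0\le h\le H$, such that
\begin{equation}\label{eq:induct}
z_h:=\Phi(x_h)\in D_0,\qquad\max\{\omega(x_h),\eta(x_h)\}\le CT/\chi+63Th ,
\end{equation}
where $C$ is the same for all $h$. By \eqref{eq:chi}, we have $CT/\chi+63T(H+1)\le A$. So, given $x_h$, Proposition \ref{prop:extend} provides a sheet $\psi_h$ through it, and this sheet is tame. Let $a_h$ be its digit, and put $x_{h+1}=\tau^{-1}\psi_h(b)$. Then $z_{h+1}=L_{a_h}(b)\in D_0$ by \eqref{eq:inside}. The bounds of Proposition \ref{prop:extend} give \eqref{eq:induct} for $h+1$. By construction, $\psi_{h+1}$ follows $\psi_h$, and
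$$\eta(x_{h+1})-\eta(x_h)=\re\big(u_{\psi_h}(b)-u_{\psi_h}(z_h)\big)-\chi .$$

Suppose that $\psi_0,\dots,\psi_{H-1}$ are distinct. Since $x_H\notin\XX_\delta$, we have
$$\eta(x_0)-\eta(x_H)\le\log(CT)-\log\delta\le T .$$
Summing over $h<H$ and applying Proposition \ref{prop:wander}, we obtain
$$H\chi\le T+6\sqrt{nT\cdot H\chi}.$$
This is false for large $T$, because $H\chi\ge e^{T/10}/n$.

Hence $\psi_h=\psi_{h+N}$ for some $h$ and some $N\ge1$. Choose such a pair with $N$ minimal. Then Proposition \ref{prop:closed} applies to $\psi_h,\dots,\psi_{h+N-1}$.
\end{proof}

\begin{proof}[Proof of Theorem A]
Choose $M$ so that $\kappa$ and the cycle lie in the disk $|z|\le M$. By Lemma \ref{lem:turning}, there is a turning height $T\ge T_0$ with $e^{-T/10}\le\log|\rho|$. Now apply Theorem B.
\end{proof}

\begin{cor}\label{cor:bounded}
If the singular orbit and a repelling cycle of period $n$ both lie in the disk $|z|\le M$, then the cycle has landing rays whose rotation number satisfies
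$$|\log\rho-2\pi ip/q|\le C\,\frac{\log(q+1)}q .$$
\end{cor}

\begin{proof}
Put $\lambda=\log|\rho|$. Every $T\ge M$ is a turning height, so we may apply Theorem B with $T=\max\{T_0,M,10\log(1/\lambda)\}$. If $\lambda\ge1/q$, then $T\le C\log(q+1)$, and the disk \eqref{eq:yoccoz} has diameter $36nT/q$. If $\lambda<1/q$, then $\lambda T\le C\lambda\log(e/\lambda)\le C\log(eq)/q$. In this case the right side of \eqref{eq:yoccoz} is at most $C\log(eq)/q^2$.
\end{proof}

\section{Tame pullbacks}\label{s:tame}

\subsection{The starting point}

\begin{proof}[Proof of Proposition \ref{prop:start}]
The maximum of $\re\Phi$ over $\{|\zeta|\le r\}\subset\XX$ is continuous in $r$. It is at most $M$ for $r=0$, and it is unbounded. Choose $r$ for which it equals $2T$, and let $x_0$ be a point where it is attained. The Borel--Carath\'eodory inequalities give, for all $\nu$ and all $|\zeta|<r$,
$$|\Phi_\nu(\zeta)-\alpha_\nu|\le\frac{2|\zeta|}{r-|\zeta|}(2T+M),\qquad r\,|\Phi_\nu'(0)|\le2(2T+M).$$
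The second inequality, with $\nu=0$, yields $\eta(x_0)\le\log(CT)$. The points $\tau^{-k}x_0$ with $k\ge1$ lie in $\{|\zeta|\le re^{-\chi}\}$, so the first yields $\omega(x_0)\le CT/\chi$.

Finally, $\re\Phi(x_0)=2T$, and
$$|\Phi(x_0)|=|E(\Phi(\tau^{-1}x_0))|\le e^{2T}+M\le2e^{2T}.$$
Hence $\Phi(x_0)\in D_0$.
\end{proof}

\subsection{Extension over the window}

Let $x$ be as in Proposition \ref{prop:extend}, and put $z_k=\Phi(\tau^{-k}x)$. This is a backward orbit of $z_0\in D_0$, with $|z_k|\le\omega(x)\le A$ for $k\ge1$. We pull the window back along it, giving up a little room at each step. Set
$$K=\lceil e^{T/2}\rceil,\qquad B_k=D_{3-k/K}\quad(0\le k\le K).$$
By Lemma \ref{lem:nested},
\begin{equation}\label{eq:diamB}
\operatorname{diam}_{B_{k-1}}B_k\le8T+8+2\log K\le10T .
\end{equation}

The next lemma is the only place where we use that $T$ is a turning height.

\begin{lemma}\label{lem:pullback}
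Let $f_0=\id$. For $1\le k\le K$ there is a holomorphic map $f_k\colon B_{k-1}\to\C$ such that $f_k(z_0)=z_k$ and $E\circ f_k=f_{k-1}$. The function $e^{f_k}$ is injective, and
\begin{equation}\label{eq:thin}
|f_k-z_k|\le63T\quad\text{on }B_k .
\end{equation}
\end{lemma}

\begin{proof}
We argue by induction on $k$, and first show that $f_{k-1}$ omits $\kappa$ on $B_{k-1}$. Suppose that $f_{k-1}(z)=\kappa$ for some $z\in B_{k-1}$. Applying $E$ repeatedly, we get
$$f_{k-j}(z)=c_j\qquad(1\le j\le k).$$
In particular $c_k=z$, so $\re c_k>T$. By \eqref{eq:turning}, we have $|c_i|\ge e^T/2$ for some $1\le i<k$. On the other hand, $1\le k-i\le k-1$ and $z\in B_{k-1}\subset B_{k-i}$. So \eqref{eq:thin} for the index $k-i$ gives
$$|c_i|=|f_{k-i}(z)|\le A+63T<e^T/2,$$
a contradiction.

Therefore $f_{k-1}-\kappa$ has a holomorphic logarithm $f_k$ on $B_{k-1}$, and we choose it so that $f_k(z_0)=z_k$. Since $E^{k-1}\circ f_{k-1}=\id$, the function $e^{f_k}=f_{k-1}-\kappa$ is injective. Lemma \ref{lem:hyp}(1) and \eqref{eq:diamB} give $|f_k-z_k|\le20\pi T\le63T$ on $B_k$.
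\end{proof}

After $K$ steps the window has entered the domain of linearization.

\begin{lemma}\label{lem:absorb}
Let $\nu$ be the first coordinate of $\tau^{-K}x$. Then $\tau^{-K}x\in\XX_\delta$, and $f_K(D_1)\subset\Phi_\nu(\{|\zeta|<\delta\})$.
\end{lemma}

\begin{proof}
Let $m\ge1$ be the least integer with $\tau^{-m}x\in\XX_\delta$. By \eqref{eq:chi},
$$m\le1+(A+|\log\delta|)/\chi\le Ce^{T/4+T/10}\le K/2 .$$
So $\tau^{-K}x\in\XX_\delta$, and the number $\theta=e^{-(K-m)\chi}$ satisfies $\theta\le\exp(-e^{2T/5}/C)$.

Let $\varphi$ be the germ of $\Phi^{-1}$ that sends $z_0$ to $x$. Near $z_0$ we have $f_k=\Phi\circ\tau^{-k}\circ\varphi$, because both sides are inverse branches of $E^k$ that send $z_0$ to $z_k$. Lemma \ref{lem:linear} then gives
$$|f_K'(z_0)|\le C\theta\,|f_m'(z_0)|,\qquad|z_K-\alpha_\nu|\le C\theta .$$
All the $f_k$ are univalent on $D_2=B_K$. In the hyperbolic metric of $D_2$, Lemma \ref{lem:hyp}(1) gives $\|Df_m(z_0)\|\le2\pi$, and hence $\|Df_K(z_0)\|\le C\theta$. By Lemma \ref{lem:hyp}(2) and \eqref{eq:diam},
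$$|f_K-\alpha_\nu|\le C\theta e^{18T}\quad\text{on }D_1 .$$
By \eqref{eq:chi}, the ratio of this bound to $\delta$ tends to zero as $T\to\infty$. The lemma follows.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:extend}]
By Lemma \ref{lem:absorb}, there is a holomorphic map $\tilde f\colon D_1\to\XX_\delta$ with $\Phi\circ\tilde f=f_K$ and $\tilde f(z_0)=\tau^{-K}x$. Put $\psi=\tau^K\circ\tilde f$. Then $\Phi\circ\psi=E^K\circ f_K=\id$, and $\psi(z_0)=x$.

For $1\le k\le K$ we have $\Phi\circ\tau^{-k}\circ\psi=f_k$, which is bounded by $\omega(x)+63T$ according to \eqref{eq:thin}. For $k>K$, the map $\tau^{-k}\circ\psi$ takes values in $\XX_\delta$, where $|\Phi|\le C\le63T$. This proves the bound on the reach.

Since $e^{u_\psi}$ is injective, Lemma \ref{lem:hyp}(1) and \eqref{eq:diam} give $|u_\psi-u_\psi(z_0)|\le18\pi T\le63T$ on $D_0$. This proves the bound on the height.
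\end{proof}

\section{Wanderers in the torus}\label{s:wander}

Let $\psi_1,\dots,\psi_N$ be distinct tame sheets, and let $Z\subset\XX$ be the union of their images. This union is disjoint. We first show that $Z$ projects to the torus with a multiplicity that does not depend on $N$.

\begin{lemma}\label{lem:mult}
Every orbit of $\tau$ meets $Z$ in at most two points.
\end{lemma}

\begin{proof}
Suppose that $x$ and $\tau^{-k}x$ both lie in $Z$, with $k\ge2$. Then $\re\Phi(\tau^{-k}x)>T$, so
$$|\Phi(\tau^{-(k-1)}x)|=|E(\Phi(\tau^{-k}x))|\ge e^T-M>A .$$
As $k-1\ge1$, this contradicts $\omega(x)\le A$. Hence any two points of $Z$ on one orbit are consecutive.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:wander}]
The flat area of $\psi_h(D_1)$ is $S_h=\int_{D_1}|u_{\psi_h}'|^2$. By Lemma \ref{lem:mult}, the area of $Z$ is at most twice the area of the torus:
$$\sum_hS_h\le4\pi\log|\rho| .$$
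By Lemma \ref{lem:hyp}(3) and \eqref{eq:diam},
$$|u_{\psi_h}(z_h)-u_{\psi_h}(z_h')|^2\le\frac{9T}\pi S_h .$$
The Cauchy--Schwarz inequality completes the proof.
\end{proof}

\section{Closed chains}\label{s:chains}

In this section we prove Proposition \ref{prop:closed}. We index the sheets periodically by $j\in\Z$. Let $a_j$ be the digit of $\psi_j$, and consider the periodic addresses
$$s^j=(a_{j-1},a_{j-2},a_{j-3},\dots).$$
Then $\sigma s^{j+1}=s^j$. We write $g_j$ for the tail $g_{s^j}\colon[2T,\infty)\to\C$.

\subsection{The ray}

By \eqref{eq:inside}, the maps $\psi_{j+1}\circ L_{a_j}$ and $\tau^{-1}\circ\psi_j$ are both defined on $\Delta$. They are lifts of $L_{a_j}$ under $\Phi$, and they agree at $b$. So they agree on all of $\Delta$. Since $g_j(b)\in\Delta$ and $g_{j+1}(2T)=L_{a_j}(g_j(b))$, we obtain
\begin{equation}\label{eq:match}
\psi_{j+1}(g_{j+1}(2T))=\tau^{-1}\psi_j(g_j(b)).
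\end{equation}

The intervals $F^k([2T,b])$, $k\in\Z$, tile $(0,\infty)$. Define $\gamma\colon(0,\infty)\to\XX$ by
$$\gamma(F^k(t))=\tau^k\psi_k(g_k(t)),\qquad t\in[2T,b],\ k\in\Z .$$
By \eqref{eq:match}, the curve $\gamma$ is well defined and continuous. It avoids $\{\zeta=0\}$ and satisfies
\begin{equation}\label{eq:periodic}
\gamma\circ F^N=\tau^N\circ\gamma .
\end{equation}
Being connected, it lies in a single component $\{\nu\}\times\C$. So \eqref{eq:periodic} forces $N=nq$ for an integer $q$, and $\tau^N$ is multiplication by $\rho^q$. In particular, $\gamma(t)\to(\nu,0)$ as $t\to0$.

Put $\gamma_j=\tau^{-j}\circ\gamma\circ F^j$. By \eqref{eq:periodic}, this curve depends only on $j$ modulo $N$. For $t\in[2T,b]$ and $k\ge0$ we have
$$\Phi(\gamma_j(F^k(t)))=E^k(g_{j+k}(t))=g_j(F^k(t)).$$
So $\Phi\circ\gamma_j$ extends the tail $g_j$ to $(0,\infty)$. Moreover,
$$E\circ\Phi\circ\gamma_j=\Phi\circ\gamma_{j-1}\circ F .$$
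Thus the curves $\Phi\circ\gamma_j$ form a cycle of periodic rays. The $j$-th ray lands at $\alpha_{\nu-j}$, so every point of the cycle is a landing point.

\subsection{The period and the multiplier}

Let us check that the period of the rays is exactly $N$. If $s^j=s^0$, then $\gamma_j$ and $\gamma_0$ are lifts of the same ray. Since the landing points coincide, both lifts tend to $(\nu,0)$, and $\Phi$ is injective near that point. So $\gamma_j=\gamma_0$ for small $t$, and hence for all $t$. Evaluating at $t=2T$, we see that $\psi_j$ and $\psi_0$ have a common value. Hence they coincide, and $N$ divides $j$.

Let $u(t)$ be a continuous logarithm of the $\zeta$-coordinate of $\gamma(t)$. By \eqref{eq:periodic}, there is an integer $p$ such that
$$u(F^N(t))-u(t)=q\log\rho-2\pi ip .$$
The fraction $p/q$ records the homotopy class of the ray in the torus. Taken modulo $1$, it is the \emph{rotation number} of the ray, exactly as for polynomials \cite{Hu}.

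On $F^k([2T,b])$, the function $u\circ F^k$ differs from $u_{\psi_k}\circ g_k$ by a constant. Therefore
$$q\log\rho-2\pi ip=\sum_{k=0}^{N-1}\Big(u_{\psi_k}(g_k(b))-u_{\psi_k}(g_k(2T))\Big).$$
Proposition \ref{prop:wander} now gives $|q\log\rho-2\pi ip|^2\le36\,nqT\log|\rho|$. Dividing by $q^2$, we obtain \eqref{eq:yoccoz}. This completes the proof of Proposition \ref{prop:closed}. \qed

\section{Ghost limbs}\label{s:ghost}

We need the standard fact that landing at a repelling point is stable; for polynomials see \cite{GM}.

\begin{lemma}\label{lem:stable}
Suppose that a ray $g_s$ of period $N$ lands at a repelling point $w_0$ for the parameter $\kappa_0$. Then, for all $\kappa$ near $\kappa_0$, it lands at the unique fixed point of $E_\kappa^N$ near $w_0$.
\end{lemma}

\begin{proof}
Choose a small disk $V$ about $w_0$ such that $E_{\kappa_0}^N$ is injective near $\overline V$ and its inverse branch maps $\overline V$ into $V$. For $\kappa$ near $\kappa_0$ the same holds, with an inverse branch $G_\kappa$. Choose $t_1$ so that $g_s([t_1,F^N(t_1)])\subset V$ for $\kappa_0$.

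Each ray of the cycle is the image of another one, so none of them contains $\kappa_0$. Their parts with $t\ge t_1$ are obtained from the tails by finitely many lifts. Hence these parts persist for nearby $\kappa$ and vary continuously. The formula $g_s(F^{-N}(t))=G_\kappa(g_s(t))$ then extends $g_s$ to all $t>0$, and the extension converges to the fixed point of $G_\kappa$. The other rays of the cycle are its forward images.
\end{proof}

\begin{proof}[Proof of Theorem C]
Suppose that $\kappa_1\in Y$ is non-escaping and that $\alpha(\kappa_1)$ is repelling. By Theorem A, a ray $g_s$ of some period $N$ lands at $\alpha(\kappa_1)$. For $\kappa\in Y$, let $w(\kappa)$ be the landing point of $g_s$. It is repelling because $\kappa$ is regular, and it depends continuously on $\kappa$ by Lemma \ref{lem:stable}.

The set $\{\kappa\in Y:w(\kappa)=\alpha(\kappa)\}$ is nonempty and closed in $Y$. It is also open in $Y$: both points are fixed by $E_\kappa^{nN}$, and a repelling fixed point has a locally unique continuation. So this set is all of $Y$. Then $\alpha(\kappa)$ is repelling throughout $Y$, contrary to the hypothesis.
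\end{proof}

\appendix
\section{Hyperbolic estimates}\label{app}

\begin{lemma}\label{lem:hyp}
Let $u$ be holomorphic on a simply connected domain $D\subsetneq\C$, and let $z,z'\in D$ be at hyperbolic distance $d$.
\begin{enumerate}
\item If $e^u$ is injective, then $\|Du\|\le2\pi$. Hence $|u(z)-u(z')|\le2\pi d$.
\item If $u$ is injective, then $|u(z)-u(z')|\le\|Du(z)\|\,e^{2d}$.
\item In general, $\displaystyle|u(z)-u(z')|^2\le\frac d\pi\int_D|u'|^2$.
\end{enumerate}
\end{lemma}

\begin{proof}
We may assume that $D$ is the unit disk, $z=0$ and $z'=r=\tanh(d/2)$. Then $\|Du(0)\|=|u'(0)|/2$.

In (1), the map $u$ is univalent, and no two points of its image differ by $2\pi i$. So the image contains no disk of radius greater than $\pi$. Koebe's one-quarter theorem gives $|u'(0)|\le4\pi$.

In (2), the growth theorem gives
$$|u(r)-u(0)|\le|u'(0)|\frac r{(1-r)^2}=\|Du(0)\|\,\frac{e^{2d}-1}2 .$$

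In (3), write $u=\sum\beta_kz^k$. Then
$$|u(r)-u(0)|^2\le\sum_{k\ge1}k|\beta_k|^2\cdot\sum_{k\ge1}\frac{r^{2k}}k=\frac1\pi\int_D|u'|^2\cdot\log\frac1{1-r^2},$$
and $\log\frac1{1-r^2}=2\log\cosh(d/2)\le d$.
\end{proof}

\begin{lemma}\label{lem:nested}
Let $B\subset B'$ be concentric disks in the hyperbolic plane, of radii $r$ and $r+\epsilon$, where $0<\epsilon\le1$. Then
$$\operatorname{diam}_{B'}B\le2r+2+2\log(1/\epsilon).$$
\end{lemma}

\begin{proof}
In the disk model, the Euclidean radii are $\tanh(r/2)$ and $\tanh((r+\epsilon)/2)$. So the radius of $B$ in the hyperbolic metric of $B'$ is
$$\log\frac{\tanh\frac{r+\epsilon}2+\tanh\frac r2}{\tanh\frac{r+\epsilon}2-\tanh\frac r2}=\log\frac{\sinh(r+\epsilon/2)}{\sinh(\epsilon/2)}\le r+1+\log\frac1\epsilon .\qedhere$$
\end{proof}

\end{document}
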